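\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bom}{\boldsymbol{\omega}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Steepening of small periodic waves]{Steepening of arbitrarily small periodic solutions of the Whitham and fractional Korteweg-de Vries equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Whitham equation on a circle of any length has solutions which start arbitrarily small in any given Sobolev space, keep a small amplitude, and acquire an arbitrarily large slope. Unless they break first, they also become large in any given H\"older space above the scaling exponent $1/2$. Slopes grow in the same way for the quadratic and cubic fractional Korteweg-de Vries equations with $\alpha=-1/2$, and with Baire generic $\alpha\in(-1,0)$.
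\end{abstract}
\maketitle

\section{Introduction}

This paper concerns real periodic solutions of the Whitham equation
\begin{equation}\label{whit}
\partial_tu+\mathcal L\partial_xu=-u\partial_xu,\qquad \mathcal L=\Big(\frac{\tanh D}{D}\Big)^{1/2},
\end{equation}
and of the fractional Korteweg-de Vries (fKdV) equations
\begin{align}
\partial_tu-|D|^\alpha\partial_xu&=-u\partial_xu,\label{quad}\\
\partial_tu-|D|^\alpha\partial_xu&=-u^2\partial_xu,\label{cub}
\end{align}
where $-1<\alpha<0$. Smooth data $u(0,x)=u_0(x)$ give a smooth solution on a maximal interval $[0,T^*)$. If $T^*<\infty$, the slope $\partial_xu$ is unbounded on that interval.

These equations are models for the competition between the steepening of a conservation law and a weak dispersion, see \cite{KLPS}. Sufficiently steep data lead to wave breaking \cite{HT,Hur,SW2,OP}. For small data the dispersion has a visible effect: in the quadratic case it lengthens the existence time for data of size $\eps$ from $\eps^{-1}$ to at least $\eps^{-2}$ \cite{EW1,EW2}. Saut and Wang \cite{SW} proved that on the line the small, smooth and localized solutions of \eqref{cub} are global, with slopes decaying like $t^{-1/2}$. They raised the global theory of small solutions of \eqref{whit} and \eqref{quad} as an open problem.

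The proof in \cite{SW} relies on the spreading of waves to infinity. One would like to know whether a weak dispersion prevents small waves from steepening even when they cannot spread. The periodic problem isolates this question, and we show that the answer is no.

\begin{theorem}\label{th:whit}
Fix a period, $s\geq2$ and $\beta\in(1/2,1)$. For every sufficiently small $\delta>0$ there is a trigonometric polynomial $u_0$ of that period, with mean zero and
\[
\|u_0\|_{H^s}\leq\delta,
\]
such that the solution of \eqref{whit} satisfies
\begin{equation}\label{concl}
\sup_{0\leq t\leq T}\|u(t)\|_{C^{1/2}}\leq\delta,\qquad \|\partial_xu(T)\|_{L^\infty}\geq\delta^{-1},
\end{equation}
for some $T<T^*$ with $T\leq T_\delta:=\delta^{-3}|\log\delta|^{3s+1}$. Moreover, either $T^*\leq T_\delta$, or $T$ can be chosen so that also $\|u(T)\|_{C^\beta}\geq\delta^{-1}$.
\end{theorem}

\begin{theorem}\label{th:fkdv}
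There is a dense $G_\delta$ subset of $(-1,0)$, containing $-1/2$, such that for every $\alpha$ in this set both \eqref{quad} and \eqref{cub} have the following property. For all $s\geq2$ and $\delta>0$ there are a $2\pi$-periodic trigonometric polynomial $u_0$ with $\|u_0\|_{H^s}\leq\delta$ and a time $T<T^*$ for which \eqref{concl} holds.
\end{theorem}

Thus no smallness assumption in a Sobolev space yields a uniform bound on the slope, and the rest state is unstable in every $H^s$ with $s>3/2$. The exponent $1/2$ in Theorem \ref{th:whit} is the one left invariant by the scaling of \eqref{whit} at high frequencies. The theorems stop short of wave breaking: we do not prove that $T^*$ is finite. They also leave the problem on the line untouched.

The solutions have the form $u=U+w$. The background $U$ has size $\eps$ and is built from three modes whose frequencies satisfy $\omega_1+\omega_2=\omega_3$. For suitable amplitudes its characteristics lock onto the resulting combination tone and converge to each other at a rate $\lambda\sim\eps^3$. The perturbation $w$ starts with a tiny size $\eta$ at a large frequency $N$, where the group velocity is too small to carry it away. Under the a priori assumption that $w$ is at most $\eps^{10}$ in a H\"older norm, we prove
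\begin{equation}\label{goal}
\|w(t)\|_{L^2}^2\gtrsim\eta^2e^{c\lambda t},\qquad \|w(t)\|_{H^{\alpha/2}}\lesssim N^{\alpha/2}\|w(t)\|_{L^2}.
\end{equation}
The first estimate shows that the assumption must fail, unless the solution breaks first. The second shows that it fails at a very small scale, so that slightly stronger norms are then huge.

Growth of Sobolev norms for dispersive equations has a large literature, starting in the semilinear case with works such as \cite{CKSTT}. The closest results to ours are due to Maspero and Murgante \cite{MM}, for a fractional quasilinear Schr\"odinger equation, and to Langella, Maspero, Murgante and Terracina \cite{LMMT}, for gravity waves with nonzero constant vorticity under a rationality condition. We owe to these papers the idea that resonant low modes can create a steady transport field, whose effect on high frequencies is detected by a positive commutator. There a high Sobolev norm becomes large while the slope stays small, and the field comes from two modes with equal frequencies.

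For \eqref{whit}--\eqref{cub} distinct modes have distinct frequencies, and we have to go to the next order. The interactions involved are near-resonant versions of the five-wave interactions known for water waves \cite{CW,DLZ}. To reach large slopes we estimate $w$ only in $L^2$ and in a negative Sobolev space, where a cubic correction taken from the Hamiltonian removes the loss of derivatives. This correction is in the spirit of the modified energies of \cite{HITW}. The use of approximate solutions of high order in instability proofs follows Grenier \cite{Gre}. The amplification of short waves by a converging current is classical in physics \cite{LHS}.

We close the section with notation. We write $\T=\R/2\pi\Z$, $\langle\cdot,\cdot\rangle$ for the $L^2(\T)$ product, $\widehat v(j)$ for Fourier coefficients, and $\Pi$ for the projection onto functions of mean zero. We put
\[
\gamma=1+\alpha,\qquad \omega(\xi)=\operatorname{sgn}(\xi)|\xi|^\gamma,\qquad L=|D|^\alpha\Pi,\qquad \|v\|_*=\|L^{1/2}v\|_{L^2}.
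\]
The function $\omega$ is odd and increasing. It is strictly concave, hence strictly subadditive, on $(0,\infty)$. For $n\in\Z^3$ we set $|n|=|n_1|+|n_2|+|n_3|$. The constants in $\lesssim$ and $O(\cdot)$ may depend on all fixed parameters, but not on $\eps$ or $t$. For functions on $\T^3$, a bound $O(\eps^m)$ holds for every derivative.

\section{The background wave}

In Section \ref{sec:triples} all three equations will be reduced to
\begin{equation}\label{model}
\partial_tu+\partial_x\big(Lu+F(u)\big)=f,\qquad F(u)=\frac{u^2}2+\frac{\kappa u^3}3,
\end{equation}
for functions of mean zero on $\T$, with $\kappa\in\R$ and a very small force $f$. This section constructs $U$ and states the quantitative form of our results.

Let $\bk=(k_1,k_2,k_3)$ be positive integers such that
\begin{equation}\label{res}
\omega(k_1)+\omega(k_2)=\omega(k_3).
\end{equation}
Put $\bom=(\omega(k_1),\omega(k_2),\omega(k_3))$, $n_*=(-1,-1,1)$ and $p=n_*\cdot\bk$. Then $n_*\cdot\bom=0$, while $p>0$ by subadditivity. We call $\bk$ \emph{nonresonant of order} $M\geq3$ if the following conditions hold.
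\begin{itemize}
\item[(N1)] For $2\leq|n|\leq M$, one has $n\cdot\bk\neq0$ and $\omega(n\cdot\bk)\neq n\cdot\bom$.
\item[(N2)] For $1\leq|n|\leq3$ and $n\neq\pm n_*$, one has $n\cdot\bom\neq0$.
\item[(N3)] For $|n|=3$, there are no nonzero integers $j,j'$ with $j+j'=n\cdot\bk$ and $\omega(j)+\omega(j')=n\cdot\bom$.
\end{itemize}

Given $\Omega\in\R^3$, we view a function of $\theta\in\T^3$ as a function of $(t,x)$ through $\theta=\bk x-\Omega t$. Thus $\partial_x=\bk\cdot\partial_\theta$ and $\partial_t=-\Omega\cdot\partial_\theta$. By a \emph{polynomial} on $\T^3$ we mean a polynomial in the quantities $A_je^{\pm\ii\theta_j}$, where $A\in\R^3$. Its part of degree $m$ contains only harmonics $e^{\ii n\cdot\theta}$ with $|n|\leq m$ and $|n|\equiv m$ modulo $2$. We write $I_j=A_j^2$.

\begin{lemma}\label{le:U}
Let $\bk$ be nonresonant of order $M$. There are a real even polynomial $U=2\sum_jA_j\cos\theta_j+O(|A|^2)$, containing only harmonics with $1\leq|n|\leq M$, and a vector $\Omega=\bom+\Omega^{(2)}(I)+O(|A|^4)$, polynomial in $I$ with $\Omega^{(2)}$ linear, such that
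\[
\mathcal R:=\partial_tU+\partial_x\big(LU+F(U)\big)
\]
has only terms of degree greater than $M$. Put $B=F'(U)$ and $D_t=\partial_t+B\partial_x$. Then there are a real odd polynomial $\zeta=O(|A|)$, a linear form $V(I)$ and a real number $\Lambda$ such that
\begin{equation}\label{zeta}
B+D_t\zeta=V(I)+2\Lambda A_1A_2A_3\cos(n_*\cdot\theta)+O(|A|^4).
\end{equation}
The number $\Lambda$ and the coefficients of $\Omega^{(2)}$ and $V$ are polynomials in $\kappa$.
\end{lemma}

\begin{proof}
Write $U=\sum U_ne^{\ii n\cdot\theta}$ with $U_n=U_{-n}$ real, and normalize $U_0=0$ and $U_{\pm e_j}=A_j$. The $n$th Fourier coefficient of $\mathcal R$ is $\ii$ times
\begin{equation}\label{Un}
\big(\omega(n\cdot\bk)-n\cdot\Omega\big)U_n+(n\cdot\bk)F(U)_n,
\end{equation}
which vanishes for $n=0$. Let $2\leq m\leq M$, and suppose that $U$ is known below degree $m$ and $\Omega$ below degree $m-1$. Then $F(U)$ is known up to degree $m$. For $n=\pm e_j$, the coefficient $F(U)_n$ is $A_j$ times a polynomial in $I$, so the vanishing of \eqref{Un} in degree $m$ determines $\Omega_j$ in degree $m-1$. For $2\leq|n|\leq m$ it determines $U_n$ in degree $m$, by (N1).

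The left side of \eqref{zeta} equals $-\Omega\cdot\partial_\theta\zeta+B(1+\partial_x\zeta)$. In degree $m\leq3$ it is $-\bom\cdot\partial_\theta\zeta^{(m)}$ plus a real even polynomial determined by the lower degrees. By (N2), we can choose $\zeta^{(m)}$ to remove every harmonic except $0$ and $\pm n_*$, and we give $\zeta$ no component on these. The harmonic $0$ occurs only in degree $2$. The harmonics $\pm n_*$ occur only in degree $3$, with the factor $A_1A_2A_3$. None of the divisors depends on $\kappa$.
\end{proof}

Define the linear form
\[
\Theta(I)=n_*\cdot\Omega^{(2)}(I)-pV(I).
\]
We call $\bk$ \emph{admissible of order} $M$ for $(\alpha,\kappa)$ if it is nonresonant of order $M$, if $\Lambda\neq0$, and if two of the coefficients of $\Theta$ have opposite signs. A triple that is admissible for $(\alpha,0)$ remains admissible for small $|\kappa|$.

Let $\bk$ be admissible. We can then fix $\bar A\in\R^3$ such that $\Theta(\bar A_1^2,\bar A_2^2,\bar A_3^2)=0$ and $\Lambda\bar A_1\bar A_2\bar A_3>0$. From now on $A=\eps\bar A$, and
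\[
\lambda=2p\Lambda A_1A_2A_3\sim\eps^3,\qquad \phi=n_*\cdot\theta+p\zeta,\qquad \sigma=1+\partial_x\zeta=\partial_x\phi/p.
\]
Since $D_t(n_*\cdot\theta)=-n_*\cdot\Omega+pB$, identity \eqref{zeta} and its $x$ derivative give
\begin{equation}\label{lock}
D_t\phi=\lambda\cos\phi+O(\eps^4),\qquad D_t\sigma=-(\partial_xB+\lambda\sin\phi)\sigma+O(\eps^4).
\end{equation}
The first identity expresses the locking of the characteristics.

\begin{theorem}\label{th:quant}
Let $s\geq2$ and $\max(-\alpha,1+\alpha)<\beta_0<\beta<1$. Let $P$ and $M$ be integers with
\begin{equation}\label{PM}
P\geq\frac{100}{|\alpha|(\beta-\beta_0)},\qquad M\geq P(s+1)+11,
\end{equation}
and let $\bk$ be admissible of order $M$ for $(\alpha,\kappa)$. For every small $\eps>0$ there is a trigonometric polynomial $u_0$ of mean zero, with $\|u_0\|_{H^s}\lesssim\eps$, which has the following property.

If $u$ is a smooth solution of \eqref{model} of mean zero on an interval $[0,T^*)$, with $u(0)=u_0$ and $\|f(t)\|_{H^1}\leq\eps^M$, then there is $T_0\leq T^*$ such that
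\[
T_0\lesssim\eps^{-3}|\log\eps|,\qquad \sup_{0\leq t<T_0}\|u(t)\|_{C^{\beta_0}}\lesssim\eps,
\]
and either $T_0=T^*$ or $\|u(T_0)\|_{C^\beta}\geq\eps^{-1}$.
\end{theorem}

The proof occupies the next two sections. We take
\begin{equation}\label{data}
u_0=U|_{t=0}+\eta(1+\sin px)\cos Nx,\qquad N=\lceil\eps^{-P}\rceil,\qquad \eta=\eps N^{-s},
\end{equation}
and put $\eta_*=\eta N^{\alpha/2}$. By \eqref{PM}, for small $\eps$,
\begin{equation}\label{sizes}
N^\alpha\leq\eps^{100},\qquad \eps^M\leq\eps^{10}\eta_*.
\end{equation}
The difference $w=u-U$ has mean zero and solves
\begin{equation}\label{w}
\partial_tw+\partial_x(Lw+Bw+G)=g,\qquad G=\Big(\frac12+\kappa U\Big)w^2+\frac\kappa3w^3,
\end{equation}
where $g=f-\mathcal R$ satisfies $\|g\|_{H^1}\lesssim\eps^M$. Initially $\|w\|_*\lesssim\eta_*$ and $\|w\|_{C^{\beta_0}}\lesssim\eta N\leq\eps^{100}$. Let $T_0$ be the largest time, not exceeding $\min(T^*,\eps^{-4})$, such that
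\begin{equation}\label{boot}
\|w(t)\|_{C^{\beta_0}}<\eps^{10}\qquad\text{for }0\leq t<T_0.
\end{equation}
Since $\beta_0>-\alpha/2$, on this interval we have
\begin{equation}\label{L2star}
\|w\|_{L^2}^2\leq\|w\|_*\|w\|_{H^{-\alpha/2}}\lesssim\eps^{10}\|w\|_*.
\end{equation}
Finally we fix numbers $\gamma<\gamma_1<\gamma_2<\gamma_3<\gamma_4<1$.

\section{Estimates on $\|w\|_{H^{\alpha/2}}$}

The goal of this section is to bound the growth rate of $\|w\|_*^2$ strictly below $\lambda$.

\begin{theorem}\label{th:weak}
For $0\leq t<T_0$ one has $\|w(t)\|_*^2\lesssim\eta_*^2e^{\gamma_3\lambda t}$.
\end{theorem}

We first treat the linear part of \eqref{w}. In this paragraph and the next lemma, write $\theta=\bk x+\vartheta$, with a parameter $\vartheta\in\T^3$ that will be set equal to $-\Omega t$. Let $\cA^\mu$ be the set of finite sums
\[
S=\Pi\sum_ne^{\ii n\cdot\theta}s_n(D)\,\Pi,
\]
where each $s_n$ agrees for large $|j|$ with a function satisfying $|s_n^{(l)}(\xi)|\lesssim|\xi|^{\mu-l}$ for all $l\geq0$. We call the numbers $s_n(j)$, with $j\neq0$ and $j+n\cdot\bk\neq0$, the \emph{entries} of $S$. Clearly $|\langle Sv,v\rangle|\lesssim\|v\|_{H^{\mu/2}}^2$.

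If $\partial_tv+\partial_x(L+B)v=0$ and $v$ has mean zero, then $\frac{\diff}{\diff t}\langle Sv,v\rangle=\langle(\cD S)v,v\rangle$, where
\[
\cD S=-\Omega\cdot\partial_\vartheta S+\Pi(L+B)\partial_xS-S\partial_x(L+B)\Pi .
\]

\begin{lemma}\label{le:Q}
There are a real polynomial $\rho=1+O(\eps)$ and self-adjoint operators $Q_1,Q_2,Q_3\in\cA^{2\alpha}$, with entries independent of $\eps$, such that
\[
Q=L^{1/2}\rho L^{1/2}+\eps Q_1+\eps^2Q_2+\eps^3Q_3
\]
satisfies, for small $\eps$ and all real $v$ of mean zero,
\[
\langle(\cD Q)v,v\rangle\leq\gamma_1\lambda\|v\|_*^2+C\eps^2\sum_{j=1}^3|\widehat v(k_j)|^2.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: properties of $\cD$.}
Expand $\cD=\sum_l\eps^l\cD_l$. The operator $\cD_0$ multiplies the entry $s_n(j)$ by $\ii d_n(j)$, where
\[
d_n(j)=\omega(j+n\cdot\bk)-\omega(j)-n\cdot\bom.
\]
For $b=e^{\ii ax}$ and $S=e^{\ii a'x}s(D)$, with $s$ of order $\mu$, the operator $b\partial_xS-S\partial_xb$ has the symbol
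\begin{equation}\label{comm}
\ii(j+a')s(j)-\ii(j+a)s(j+a)=\ii\big((a'-a)s(j)-a\,js'(j)\big)+\text{order }(\mu-1)
\end{equation}
for large $|j|$. Hence every $\cD_l$ preserves $\cA^\mu$. It also preserves self-adjointness. Since $B$ has real Fourier coefficients, it turns real entries into purely imaginary ones.

\smallskip
\textbf{Step 2: the principal part.}
Let $\rho$ be the Taylor polynomial of degree $3$ in $\eps$ of $\sigma^{-\gamma}$. It is real and even, and \eqref{lock} gives
\begin{equation}\label{rho}
D_t\rho-\gamma\rho\,\partial_xB=\gamma\lambda\sin(n_*\cdot\theta)+O(\eps^4).
\end{equation}
We apply \eqref{comm} with $s(j)=|j|^\alpha+\text{order }(\alpha-1)$. We also use that $[L\partial_x,L^{1/2}\rho L^{1/2}]$ has order $2\alpha$, and that $\alpha-1<2\alpha$. This yields
\begin{equation}\label{DQ0}
\cD(L^{1/2}\rho L^{1/2})=L^{1/2}(D_t\rho-\gamma\rho\,\partial_xB)L^{1/2}+\sum_{m\geq1}\eps^mW_m .
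\end{equation}
The sum is finite, and each $W_m\in\cA^{2\alpha}$ is self-adjoint with imaginary entries. It contains only harmonics with $|n|\leq m$ and $|n|\equiv m$ modulo $2$.

\smallskip
\textbf{Step 3: the divisors.}
Let $j\neq0$ and $j+n\cdot\bk\neq0$. If $|n|=1$, then $d_n(j)\neq0$ by strict subadditivity. If $|n|=3$, then $d_n(j)\neq0$ by (N3).

If $|n|=2$, write $n\cdot\bk=\xi+\xi'$ and $n\cdot\bom=\omega(\xi)+\omega(\xi')$, with $\xi,\xi'\in\{\pm k_1,\pm k_2,\pm k_3\}$. Suppose $d_n(j)=0$. The four nonzero numbers $\xi,\xi',j,-j-n\cdot\bk$ have sum zero, and so do their images under $\omega$. Subadditivity excludes that three of them have the same sign. Strict concavity then shows that they form two pairs of opposite numbers. Since $\xi+\xi'\neq0$, both $j$ and $j+n\cdot\bk$ belong to $\{\pm k_1,\pm k_2,\pm k_3\}$.

Finally, for $1\leq|n|\leq3$ and $n\neq\pm n_*$, condition (N2) shows that $1/d_n$ is a symbol of order $0$ for large $|j|$.

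\smallskip
\textbf{Step 4: the corrections.}
For $m=1,2,3$ in turn, let
\[
Z_m=W_m+\sum_{1\leq l<m}\cD_{m-l}Q_l .
\]
We define the entries of $Q_m$ as those of $Z_m$ divided by $-\ii d_n(j)$, except in the following three cases, where we set them equal to zero:
\begin{itemize}
\item[(a)] $m=2$ and $n=0$;
\item[(b)] $m=2$, $|n|=2$ and $d_n(j)=0$;
\item[(c)] $m=3$, $n=\pm n_*$ and $\max(|j|,|j+n\cdot\bk|)>J$, with $J$ to be chosen.
\end{itemize}
These cases are invariant under taking adjoints, and $d_{-n}(j+n\cdot\bk)=-d_n(j)$. By induction, $Q_m\in\cA^{2\alpha}$ is self-adjoint with real entries, and $Z_m$ is self-adjoint with imaginary entries and has the same restriction on its harmonics as $W_m$.

The operator $Z_m+\cD_0Q_m$ consists of the entries of $Z_m$ listed in (a)--(c). Those in (a) are both real and imaginary, so they vanish. Those in (b) contribute at most $C\sum_j|\widehat v(k_j)|^2$ to the quadratic form. Those in (c) contribute at most $CJ^\alpha\|v\|_*^2$, with $C$ independent of $J$, because $Z_3\in\cA^{2\alpha}$ does not depend on $J$. With \eqref{rho} and \eqref{DQ0}, we obtain
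\[
\langle(\cD Q)v,v\rangle\leq\big(\gamma\lambda+CJ^\alpha\eps^3+C(J)\eps^4\big)\|v\|_*^2+C\eps^2\sum_j|\widehat v(k_j)|^2 .
\]
Since $\lambda\sim\eps^3$, it suffices to fix $J$ large and then to take $\eps$ small.
\end{proof}

The modes $k_j$ are controlled by the symplectic structure.

\begin{lemma}\label{le:tan}
For $0\leq t<T_0$ and $j=1,2,3$,
\[
|\widehat w(t,k_j)|\lesssim\eps\sup_{0\leq t'\leq t}\|w(t')\|_*+\eps^{M-8}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal M=\partial_t+\partial_x(L+B)$. For a smooth function $\psi$ of mean zero, \eqref{w} and the symmetry of $L+B$ give
\begin{equation}\label{sympl}
\frac{\diff}{\diff t}\int w\,\partial_x^{-1}\psi\,\diff x=\int\big(G\psi+g\,\partial_x^{-1}\psi+w\,\partial_x^{-1}\mathcal M\psi\big)\diff x .
\end{equation}
We use the functions
\[
\psi_j=\eps^{-1}\partial_{\theta_j}U=-2\bar A_j\sin\theta_j+O(\eps),\qquad \widetilde\psi_j=\partial_{A_j}U=2\cos\theta_j+O(\eps),
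\]
which have mean zero by (N1). Differentiating the definition of $\mathcal R$ in $\theta_j$ and in $A_j$, we find
\[
\mathcal M\psi_j=O(\eps^M),\qquad \mathcal M\widetilde\psi_j=\eps\sum_l(\partial_{A_j}\Omega_l)\psi_l+O(\eps^M).
\]
Put $a_j=\int w\,\partial_x^{-1}\psi_j\,\diff x$ and $\widetilde a_j=\int w\,\partial_x^{-1}\widetilde\psi_j\,\diff x$. These vanish at $t=0$, because the frequencies of $w(0)$ are larger than those of $U$. Let $H=\eps^{10}\sup_{t'\leq t}\|w(t')\|_*+\eps^M$. By \eqref{sympl} and \eqref{L2star}, on $[0,t]$ we have
\[
|a_j'|\lesssim H,\qquad |\widetilde a_j'|\lesssim H+\sum_l|a_l|.
\]
Since $t\leq\eps^{-4}$, it follows that $|a_j|+|\widetilde a_j|\lesssim\eps^{-8}H$. The leading terms of $\psi_j$ and $\widetilde\psi_j$ show that $|\widehat w(k_j)|\lesssim|a_j|+|\widetilde a_j|+\eps\|w\|_*$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:weak}]
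Let $\mathcal G=(\frac16+\frac\kappa3U)w^3+\frac\kappa{12}w^4$ be the primitive of $G$ with respect to $w$, and define
\[
E=\langle Qw,w\rangle+2\int\rho\,\mathcal G\,\diff x .
\]
By \eqref{boot} and Lemma \ref{le:multi} in the Appendix, $E=(1+O(\eps))\|w\|_*^2$. Equation \eqref{w} gives
\begin{align*}
E'={}&\langle(\cD Q)w,w\rangle+2\operatorname{Re}\int G\,(\partial_xQ-\rho\,\partial_xL)w\,\diff x\\
&+2\int\Big(\mathcal G\,\partial_t\rho+\frac\kappa3\rho\,w^3\partial_tU-\rho\,G\,\partial_x(Bw+G)\Big)\diff x\\
&+2\operatorname{Re}\langle Qw,g\rangle+2\int\rho\,Gg\,\diff x .
\end{align*}
The terms of order $1+\alpha$ cancel in the first integral. Indeed,
\[
\partial_xQ-\rho\,\partial_xL=[\partial_xL^{1/2},\rho]L^{1/2}+\sum_{m=1}^3\eps^m\partial_xQ_m
\]
has order at most $1+2\alpha$. After integration by parts, the second line is a sum of integrals $\int aw^m\diff x$ with $3\leq m\leq6$, where the $a$ are bounded trigonometric polynomials. By Lemma \ref{le:multi}, all these terms are $O(\eps^{10}\|w\|_*^2)$. By \eqref{L2star}, the third line is $O(\eps^M\|w\|_*)$. Lemma \ref{le:Q} now yields
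\begin{equation}\label{Eineq}
E'\leq\gamma_2\lambda E+C\eps^2\sum_j|\widehat w(k_j)|^2+C\eps^M\|w\|_* .
\end{equation}

Fix $t_1<T_0$ and put $Y=\eta_*+\sup_{t\leq t_1}e^{-\gamma_3\lambda t/2}\|w(t)\|_*$. By Lemma \ref{le:tan} and \eqref{sizes}, the last two terms of \eqref{Eineq} are at most $C\eps^4Y^2e^{\gamma_3\lambda t}$ on $[0,t_1]$. Since $(\gamma_3-\gamma_2)\lambda\sim\eps^3$, Gr\"onwall's inequality gives
\[
E(t)\lesssim(\eta_*^2+\eps Y^2)e^{\gamma_3\lambda t}.
\]
Thus $Y^2\lesssim\eta_*^2+\eps Y^2$, and $Y\lesssim\eta_*$ for small $\eps$.
\end{proof}

\section{Estimates on $\|w\|_{L^2}$}

We turn to the lower bound in \eqref{goal}.

\begin{theorem}\label{th:mass}
For $0\leq t<T_0$ one has $\|w(t)\|_{L^2}^2\gtrsim\eta^2e^{\gamma_4\lambda t}$.
\end{theorem}

\begin{proof}
Put $\chi=\sigma^{-1}\sin\phi$ and $X=\int\chi w^2\diff x$. By \eqref{lock},
\[
D_t\chi-\chi\,\partial_xB=\lambda\sigma^{-1}(\cos^2\phi+\sin^2\phi)+O(\eps^4)=\lambda\sigma^{-1}+O(\eps^4).
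\]
From \eqref{w} we obtain
\[
X'=\int(D_t\chi-\chi\,\partial_xB)w^2\diff x-2\int\chi w\,\partial_xLw\,\diff x-2\int\chi w\,\partial_xG\,\diff x+2\int\chi wg\,\diff x .
\]
For nonzero integers $j,j'$ we have
\[
|\omega(j)-\omega(j')|\lesssim|j-j'|\max(|j|,|j'|)^\alpha\leq|j-j'|\,|jj'|^{\alpha/2}.
\]
Symmetrizing the second integral and using the smoothness of $\chi$, we therefore get
\[
\Big|\int\chi w\,\partial_xLw\,\diff x\Big|\lesssim\sum_{j,j'}|\widehat\chi(j'-j)|\,|\omega(j)-\omega(j')|\,|\widehat w(j)|\,|\widehat w(j')|\lesssim\|w\|_*^2 .
\]
After an integration by parts, the third integral is $O(\|w\|_{L^\infty}\|w\|_{L^2}^2)=O(\eps^{10}\|w\|_{L^2}^2)$. The fourth is $O(\eps^4\|w\|_{L^2}^2+\eps^{2M-4})$.

Now $|X|\leq\int\sigma^{-1}w^2\diff x$ and $\sigma=1+O(\eps)$. Theorem \ref{th:weak} and \eqref{sizes} give
\[
X'\geq(\lambda-C\eps^4)\int\sigma^{-1}w^2\diff x-C\eta_*^2e^{\gamma_3\lambda t}\geq\gamma_4\lambda X-C\eta_*^2e^{\gamma_3\lambda t},
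\]
and hence
\[
X(t)\geq e^{\gamma_4\lambda t}\big(X(0)-C\eta_*^2/\lambda\big).
\]
At $t=0$ we have $\chi=\sin px+O(\eps)$, so \eqref{data} gives $X(0)=(\pi+O(\eps))\eta^2$. By \eqref{sizes}, $\eta_*^2/\lambda\lesssim\eps^{97}\eta^2$. Thus $X(t)\geq\eta^2e^{\gamma_4\lambda t}$.
\end{proof}

\subsection{Proof of Theorem \ref{th:quant}}
By \eqref{data}, $\|u_0\|_{H^s}\lesssim\eps$. By \eqref{boot}, $\|u\|_{C^{\beta_0}}\lesssim\eps$ and $\|w\|_{L^2}\leq1$ on $[0,T_0)$. Theorem \ref{th:mass} then gives
\[
T_0\lesssim\lambda^{-1}|\log\eta|\lesssim\eps^{-3}|\log\eps|.
\]
In particular $T_0<\eps^{-4}$.

Suppose that $T_0<T^*$. Then $\|w(T_0)\|_{C^{\beta_0}}=\eps^{10}$. Since $\gamma_3<\gamma_4$, Theorems \ref{th:weak} and \ref{th:mass} give
\[
\|w(T_0)\|_*\lesssim N^{\alpha/2}\|w(T_0)\|_{L^2}\leq N^{\alpha/2}.
\]
Splitting at a frequency $K\geq1$ and using Bernstein's inequality, we have
\[
\|w\|_{C^{\beta_0}}\lesssim K^2\|w\|_*+K^{\beta_0-\beta}\|w\|_{C^\beta}.
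\]
Take $K=N^{|\alpha|/8}$ and $t=T_0$. The first term on the right is $O(N^{\alpha/4})=O(\eps^{25})$. Therefore, by \eqref{PM},
\[
\|w(T_0)\|_{C^\beta}\gtrsim\eps^{10}N^{|\alpha|(\beta-\beta_0)/8}\geq\eps^{-5/2}.
\]
Since $\|U\|_{C^\beta}\lesssim\eps$, the theorem follows.\qed

\section{Admissible triples}\label{sec:triples}

It remains to find admissible triples and to reduce \eqref{whit}--\eqref{cub} to \eqref{model}. Until Section \ref{sec:proofs} we take $\kappa=0$.

\subsection{The coefficients}
Put
\[
q(\xi,\xi')=\frac{\xi+\xi'}{\omega(\xi)+\omega(\xi')-\omega(\xi+\xi')},\qquad \tau(\xi)=\frac{\xi}{\omega(\xi)}=|\xi|^{-\alpha}.
\]
We compute the lowest terms in Lemma \ref{le:U}, omitting the factors $A_j$. The harmonic $\pm e_j$ carries the wave number $\pm k_j$. By \eqref{Un}, two waves $\xi,\xi'$ with different indices contribute $q(\xi,\xi')$ to $U$, and a wave paired with itself contributes $\frac12q(\xi,\xi)$. By \eqref{zeta}, the harmonics with $|n|=1,2$ satisfy
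\[
\sigma_n=\frac{n\cdot\bk}{n\cdot\bom}(U\sigma)_n
\]
to leading order. Hence one wave contributes $\tau(\xi)$ to $\sigma$, and two waves with different indices contribute
\[
\frac{\xi+\xi'}{\omega(\xi)+\omega(\xi')}\big(q(\xi,\xi')+\tau(\xi)+\tau(\xi')\big).
\]
Equation \eqref{Un} at $n=e_j$, and the mean of $U\sigma$, now give
\begin{equation}\label{OmV}
\begin{gathered}
\Omega_j^{(2)}=k_j\Big[\frac12q(k_j,k_j)I_j+\sum_{l\neq j}\big(q(k_j,k_l)+q(k_j,-k_l)\big)I_l\Big],\\
V=2\sum_j\tau(k_j)I_j .
\end{gathered}
\end{equation}

The number $\Lambda$ is the coefficient of $U\sigma$ at $n_*$. Let $(\xi_1,\xi_2,\xi_3)=(-k_1,-k_2,k_3)$ and $\tau_j=\tau(\xi_j)$. For each $l$, let $i<j$ be the two other indices. By \eqref{Un}, the coefficient of $U$ at $n_*$ is $-\tau(p)\sum_lq(\xi_i,\xi_j)$. By \eqref{res},
\[
\frac{\xi_i+\xi_j}{\omega(\xi_i)+\omega(\xi_j)}=\tau_l-\frac p{\omega(\xi_l)} .
\]
Adding the products of one wave with a pair of waves, we obtain
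\begin{equation}\label{Lam}
\Lambda=\sum_{l=1}^3\Big[q(\xi_i,\xi_j)\Big(2\tau_l-\frac p{\omega(\xi_l)}-\tau(p)\Big)+\Big(\tau_l-\frac p{\omega(\xi_l)}\Big)(\tau_i+\tau_j)\Big].
\end{equation}
These formulas are homogeneous in $\bk$. We may therefore study them on the real triples
\begin{equation}\label{real}
\bk=(1,R,r),\qquad r=(1+R^\gamma)^{1/\gamma}.
\end{equation}

\begin{lemma}\label{le:coef}
For fixed $\gamma\in(0,1)$ and large $R$, the coefficients of $I_2$ and $I_3$ in $\Theta$ have opposite signs. The function $\Lambda(\gamma,R)$ is real analytic on $(0,1)\times(0,\infty)$, and $\Lambda(1/2,R)\neq0$ for all large $R$.
\end{lemma}

\begin{proof}
As $R\to\infty$, the difference $d=r-R$ is asymptotic to $R^{1-\gamma}/\gamma$, and $p=d-1$. With $c=2/(2-2^\gamma)$, each of $q(R,R)$, $q(R,r)$ and $q(r,r)$ equals $cR^{1-\gamma}(1+o(1))$. Moreover
\[
q(r,-R)=q(R,-r)=\frac d{1-d^\gamma}=o(R^{1-\gamma}).
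\]
The numbers $q(1,\pm R)$ and $q(1,\pm r)$ are $O(R)$, and $p\tau(R)$ and $p\tau(r)$ are $O(R^{2-2\gamma})$. By \eqref{OmV}, the coefficients of $I_2$ and $I_3$ in $\Theta=\Omega^{(2)}_3-\Omega^{(2)}_1-\Omega^{(2)}_2-pV$ are therefore
\[
\tfrac c2R^{2-\gamma}(1+o(1))\quad\text{and}\quad-\tfrac c2R^{2-\gamma}(1+o(1)).
\]

In \eqref{Lam}, the numbers $p$, $\xi_l$ and $\xi_i+\xi_j$ keep fixed signs, and no denominator vanishes. So $\Lambda$ is real analytic. At $\gamma=1/2$ and $R=1$ we have $\xi=(-1,-1,4)$ and $p=2$, with $q(-1,-1)=2+\sqrt2$ and $q(-1,4)=-\frac32(1+\sqrt3)$. This gives
\begin{align*}
\Lambda(1/2,1)&=(2+\sqrt2)(3-\sqrt2)+2-3(1+\sqrt3)(4-\sqrt2)+18\\
&=12+4\sqrt2-12\sqrt3+3\sqrt6>4 .
\end{align*}
Thus $\Lambda(1/2,\cdot)$ is an analytic and algebraic function on $(0,\infty)$ which is not identically zero. It has only finitely many zeros.
\end{proof}

For $n\in\Z^3$ we shall write $\mu=n_1+n_3$ and $\nu=n_2+n_3$. For the triples \eqref{real} we then have $n\cdot\bom=\mu+\nu R^\gamma$, and $\mu=\nu=0$ exactly when $n\in\Z n_*$.

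\subsection{The exponent $\alpha=-1/2$}

\begin{proposition}\label{pr:half}
Let $\alpha=-1/2$ and $M\geq3$. For every sufficiently large integer $h\equiv14\pmod{18}$, the triple $\bk=(1,h^2,(h+1)^2)$ is admissible of order $M$.
\end{proposition}

\begin{proof}
By Lemma \ref{le:coef}, we only have to check (N1)--(N3). Put
\[
S=n\cdot\bom=\nu h+\mu,\qquad Y=n\cdot\bk=\nu h^2+2n_3h+\mu .
\]
For $|n|\leq M$ and large $h$, a polynomial identity in $S$ and $Y$ of bounded complexity can hold only coefficient by coefficient in $h$. This gives (N2), and shows that $Y\neq0$ for $n\neq0$.

Suppose that $\omega(Y)=S$, that is, $Y=S|S|$. We may assume $\nu\geq0$. If $\nu>0$, then $\nu=1$ and $n_3=\mu\in\{0,1\}$, so that $n=e_2$ or $n=e_3$. If $\nu=0$, then $n_3=n_2=0$ and $|n_1|\leq1$. This proves (N1).

Suppose now that $j,j'$ violate (N3). Then $S\neq0$, since otherwise $j'=-j$ and $Y=0$. We may assume $S>0$. The numbers $y=\omega(j)$ and $y'=\omega(j')$ have integer squares and the nonzero integer sum $S$, so they are integers. As $Y=y|y|+y'|y'|$, one of the following holds:
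\begin{itemize}
\item[(a)] $y,y'>0$, and $2Y-S^2=(y-y')^2$ is a perfect square;
\item[(b)] $yy'<0$, and $Y/S=|y|+|y'|$ is an integer greater than $S$ with the same parity as $S$.
\end{itemize}

\smallskip
\textbf{Case $\nu=0$.} Either $n=(3,0,0)$ or $n=(1,-1,1)$. In the first case $Y=S=3$, and both (a) and (b) fail. In the second case $S=2$ and $Y=2h+2$. Then (a) would force $y=y'=1$ and $Y=2$, while (b) fails because $h+1$ is odd.

\smallskip
\textbf{Case $\nu=1$.} The pair $(n_1,n_3)$ is one of $(0,2)$, $(0,-1)$, $(\pm2,0)$, $(\pm2,1)$, so that $\mu\in\{-2,-1,2,3\}$. We have
\[
2Y-S^2=(h+2n_3-\mu)^2+\mu(2-\mu)-(2n_3-\mu)^2 .
\]
For large $h$, (a) forces $(2n_3-\mu)^2=\mu(2-\mu)$. Then $\mu=2$ and $n_3=1$, which is not in the list. Next, (b) forces $h+\mu$ to divide $\mu(n_1+1-n_3)$. This number is bounded and nonzero for every pair in the list, so (b) fails too.

\smallskip
\textbf{Case $\nu\geq2$.} Here $Y<S^2$, so (b) fails. If $\nu=3$, then $2Y-S^2<0$. If $\nu=2$, then $n_1=\pm1$ and $n_3\in\{0,1,2\}$, and
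\[
2Y-S^2=-4n_1h+\mu(2-\mu)
\]
is either negative or one of $4h-3$, $4h$, $4h+1$. Modulo $9$ these three numbers are $8$, $2$ and $3$, so none of them is a square.
\end{proof}

\subsection{A dense set of exponents}
Fix $R>1$ in \eqref{real}. Then $r$ is an analytic function of $\gamma$ with negative derivative, and $r\geq2^{1/\gamma}$. We first show that no resonance holds identically along this curve.

\begin{lemma}\label{le:ident}
Let $R>M\geq|n|\geq1$ and $m\in\{1,2\}$. For $1\leq i\leq m$, let $\ell_i=a_i+b_ir$ be affine functions of $r$, none identically zero, whose sum is $n\cdot\bk$. If
\[
\sum_i\omega(\ell_i)=n\cdot\bom
\]
for all $\gamma$ in a subinterval of $(0,1)$, then $|n|\leq m$.
\end{lemma}

\begin{proof}
Note that $\sum b_i=n_3$, and that $n\cdot\bk$ is not identically zero because $R>M$. Decrease $\gamma$, starting from a point of the interval where no $\ell_i$ vanishes. By analyticity the identity persists until some $\ell_i$ vanishes, say at $r=r_*$.

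The terms which vanish there add up to $\omega(r-r_*)\sum\omega(b_i)$, the sum being taken over those terms. This sum is nonzero: otherwise $m=2$ and $b_1=-b_2$, and $\ell_1+\ell_2$ would vanish identically. So these terms have an unbounded derivative near $r_*$, whereas all other terms are smooth. This is impossible. Hence the identity holds for all small $\gamma>0$.

If $b_i\neq0$, then $\omega(\ell_i)=\omega(b_i)(1+R^\gamma)+O(2^{-1/\gamma})$ as $\gamma\to0$. An entire function which vanishes to infinite order at $0$ is zero. Therefore
\begin{equation}\label{exp}
(1+R^\gamma)\sum_{b_i\neq0}\omega(b_i)+\sum_{b_i=0}\omega(a_i)=\mu+\nu R^\gamma\qquad\text{for all }\gamma\in\mathbb C.
\end{equation}
We now use the linear independence of exponentials with different bases.

If all $b_i$ vanish, then $n_3=0$, and \eqref{exp} gives $|n_1|+|n_2|\leq m$.

If no $b_i$ vanishes, choosing $R^\gamma=-1$ gives $\mu=\nu$, and then $\sum\omega(b_i)=\mu$ is constant. So either all $|b_i|=1$, or $m=2$ and $b_1=-b_2$. In both cases $\mu=\nu=n_3$ and $|n_3|\leq m$, and hence $n_1=n_2=0$.

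It remains to consider $m=2$, $b_1=n_3\neq0$ and $b_2=0$. If $|n_3|\geq2$, the bases $|n_3|$ and $|n_3|R$ differ from $1$ and $R$, and the single term $\omega(a_2)$ cannot cancel both. So $|n_3|=1$. Then \eqref{exp} reads $\omega(a_2)=n_1+n_2R^\gamma$, which gives $|n_1|+|n_2|\leq1$.
\end{proof}

\begin{proposition}\label{pr:dense}
For each $M\geq3$, the exponents $\alpha$ which have an admissible triple of order $M$ are dense in $(-1,0)$.
\end{proposition}

\begin{proof}
Let $\mathcal I\subset(0,1)$ be an open interval of values of $\gamma$. By Lemma \ref{le:coef}, we can choose an integer $R>M$ with $\Lambda(1/2,R)\neq0$, and shrink $\mathcal I$, so that on $\mathcal I$ the form $\Theta$ has coefficients of opposite signs and $R^\gamma>3$. The last inequality gives (N2).

The analytic function $\Lambda(\cdot,R)$ has isolated zeros. Using Lemma \ref{le:ident}, we shrink $\mathcal I$ again so that on $\mathcal I$ we have $\Lambda\neq0$, condition (N1), and
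\[
2\omega(n\cdot\bk/2)\neq n\cdot\bom\qquad\text{for }|n|=3.
\]

Only (N3) remains. Let $|n|=3$, with the sign chosen so that $Y=n\cdot\bk>0$. The function $\xi\mapsto\omega(\xi)+\omega(Y-\xi)$ is symmetric about $Y/2$. On $[Y/2,\infty)$ it decreases from $2\omega(Y/2)$ to $0$, with negative derivative away from $Y/2$ and $Y$. Consequently the equation
\[
\omega(\xi)+\omega(Y-\xi)=n\cdot\bom,\qquad \xi\geq Y/2,
\]
either has no solution for any $\gamma\in\mathcal I$, or has a unique solution $\xi_n\notin\{Y/2,Y\}$, which is an analytic function of $r$. By Lemma \ref{le:ident}, $\xi_n$ is not affine. We can therefore pick $r_0\in r(\mathcal I)$ at which all the derivatives $\xi_n'(r_0)$ are irrational.

Let $m_0$ be the number of branches $\xi_n$. For a large integer $K$, consider the $m_0+1$ consecutive fractions $l/K$ that follow $r_0$. Suppose that for each of them some $K\xi_n(l/K)$ is an integer. Then two of them, with $1\leq l-l'\leq m_0$, share the same $n$, and
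\[
K\big(\xi_n(l/K)-\xi_n(l'/K)\big)=(l-l')\xi_n'(r_0)+O(1/K)
\]
is an integer. This is false for large $K$. So for one of these fractions no $K\xi_n(l/K)$ is an integer. By homogeneity, the triple $(K,KR,l)$ is admissible for the exponent $\gamma\in\mathcal I$ defined by $r(\gamma)=l/K$.
\end{proof}

\subsection{Proofs of Theorems \ref{th:whit} and \ref{th:fkdv}}\label{sec:proofs}
We first note a consequence of Theorem \ref{th:quant} when $T^*$ is the maximal time of existence. If $T_0=T^*$, the slope is unbounded on $[0,T_0)$ by Lemma \ref{le:local}. If $T_0<T^*$, then $\|\partial_xu(T_0)\|_{L^\infty}\gtrsim\eps^{-1}$. In both cases there is a time $T\leq T_0$, with $T<T^*$, such that
\begin{equation}\label{both}
\sup_{t\leq T}\|u(t)\|_{C^{1/2}}\lesssim\eps,\qquad\|\partial_xu(T)\|_{L^\infty}\gtrsim\eps^{-1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:whit}]
Let the period be $2\pi\ell$. Take $\alpha=-1/2$, $\kappa=0$ and $\beta_0\in(1/2,\beta)$. Fix $P$ and $M$ as in \eqref{PM}, and a triple from Proposition \ref{pr:half}. Let $K$ be the smallest element of $\ell^{-1}\mathbb N$ with $K\geq M|\log\eps|$, and put
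\[
u(t,x)=K^{-1/2}v(K^{1/2}t,Kx),
\]
where $v$ is $2\pi$-periodic with mean zero. Then $u$ has period $2\pi\ell$, and it solves \eqref{whit} if and only if $v$ solves \eqref{model} with
\[
f=\partial_xL\big(1-\sqrt{\tanh(K|D|)}\big)v .
\]
We give $v$ the initial data of Theorem \ref{th:quant}. Since $\|v\|_{L^2}\lesssim\eps$ is conserved and $0\leq1-\sqrt{\tanh z}\leq2e^{-2z}$, we have $\|f\|_{H^1}\leq\eps^M$ for small $\eps$. So that theorem and \eqref{both} apply to $v$.

Returning to $u$, we have $\|u_0\|_{H^s}\lesssim\eps K^{s-1/2}$, and the times involved are $O(\eps^{-3}|\log\eps|^{1/2})$. The $C^{1/2}$ seminorm is unchanged by the scaling, while the $C^\beta$ seminorm and the slope are multiplied by positive powers of $K$. The theorem follows by choosing $\eps$ so that $\delta=\eps|\log\eps|^s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:fkdv}]
The substitution $u(t,x)=-v(t,-x)$ turns \eqref{quad} into \eqref{model} with $\kappa=0$ and $f=0$. For a constant $a\neq0$ and a positive integer $K$, the substitution
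\[
u(t,x)=a-\frac{K^\alpha}{2a}\,v\big(K^\gamma t,-K(x-a^2t)\big)
\]
turns \eqref{cub} into \eqref{model} with $\kappa=-K^\alpha/(4a^2)$ and $f=0$.

For an integer $m\geq2$, let $\mathcal O_m$ be the set of exponents $\alpha$ for which both equations have the stated property with $s=m$, $\delta=1/m$ and strict inequalities. This set is open by Lemma \ref{le:local}.

Suppose that $\alpha$ has a triple which is admissible for $\kappa=0$, of an order $M$ satisfying \eqref{PM} with $s=m$. Then $\alpha\in\mathcal O_m$. For \eqref{quad}, this is \eqref{both} with $\eps$ small. For \eqref{cub}, we first take $a$ small compared with $1/m$. We then take $K$ so large that the triple is admissible for the resulting $\kappa$, and finally we take $\eps$ small.

The parameters $\beta_0,\beta,P,M$ can be chosen uniformly for $\alpha$ in a compact subinterval of $(-1,0)$. So $\mathcal O_m$ is dense by Proposition \ref{pr:dense}, and it contains $-1/2$ by Proposition \ref{pr:half}. By Baire's theorem, $\bigcap_m\mathcal O_m$ has the required properties.
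\end{proof}

\section{Concluding remarks}

The main question left open is whether the solutions of Theorem \ref{th:whit} go on to break. Our estimates lose control shortly before the short waves become strongly nonlinear. At that stage the cubic terms in $E'$ are multiplied by the oscillating strain of $U$, of size $\eps$, and can no longer be absorbed by the mean compression, of size $\eps^3$. We do not know how to exclude that they return the short waves to lower frequencies.

Theorem \ref{th:fkdv} uses the exact resonance \eqref{res} on a dense set of exponents. It would be interesting to decide whether its conclusion holds for every $\alpha\in(-1,0)$.

The mechanism also requires that the background waves stay in contact with the short waves for a time of order $\eps^{-3}|\log\eps|$. Small localized waves on the line separate long before that. The global behavior of small localized solutions of the Whitham equation, raised in \cite{SW}, therefore needs different ideas.

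\section{Appendix}

We record two lemmas used above. The first is a multilinear estimate.

\begin{lemma}\label{le:multi}
Let $3\leq m\leq6$ and $\mu=\max(0,1+2\alpha)$. Let $a$ be a trigonometric polynomial, and let $S$ be a finite sum of operators $e^{\ii lx}s_l(D)$ with $|s_l(j)|\lesssim|j|^\mu$. Assume that the frequencies and coefficients of $a$, and the integers $l$, are bounded. If $\beta_0>\max(-\alpha,1+\alpha)$, and $w$ has mean zero with $\|w\|_{C^{\beta_0}}\leq1$, then
\[
\Big|\int a\,w^{m-1}Sw\,\diff x\Big|\lesssim\|w\|_{C^{\beta_0}}\|w\|_*^2 .
\]
\end{lemma}

\begin{proof}
Decompose each factor into Littlewood-Paley pieces $w_K$, with $K\geq1$ dyadic. They satisfy
\[
\|w_K\|_{L^\infty}\lesssim K^{-\beta_0}\|w\|_{C^{\beta_0}},\qquad K^{-\mu}\|Sw_K\|_{L^2}+\|w_K\|_{L^2}\lesssim K^{-\alpha/2}\|w\|_* .
\]
A term vanishes unless its two largest frequencies are comparable, say to $K$. At least one of these two factors does not carry $S$, and we estimate it in $L^\infty$. We estimate the factor carrying $S$ and one further factor in $L^2$, and any remaining factors in $L^\infty$. The terms with a given $K$ then contribute at most
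\[
C(1+\log K)^mK^{\mu-\alpha-\beta_0}\|w\|_{C^{\beta_0}}\|w\|_*^2 .
\]
This is summable, since $\mu-\alpha=\max(-\alpha,1+\alpha)<\beta_0$.
\end{proof}

The second is the standard local theory, see for instance \cite{Kato}.

\begin{lemma}\label{le:local}
For smooth periodic data, each of \eqref{whit}--\eqref{cub} has a unique smooth solution on a maximal interval $[0,T^*)$. Its mean and its $L^2$ norm are conserved. If $T^*<\infty$, then $\limsup_{t\to T^*}\|\partial_xu(t)\|_{L^\infty}=\infty$.

For \eqref{quad} and \eqref{cub}, if $T<T^*$, then the solutions with the same data and with exponents $\alpha'$ close to $\alpha$ exist on $[0,T]$. They converge to $u$ in $C([0,T];H^2)$ as $\alpha'\to\alpha$.
\end{lemma}

The dispersive terms are skew-adjoint Fourier multipliers and drop out of the $H^s$ energy identities, so the first part is proved as for a scalar conservation law. For the second part, the difference $z$ of the two solutions satisfies, as long as $\|z\|_{H^2}\leq1$,
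\[
\frac{\diff}{\diff t}\|z\|_{H^2}\leq C\|z\|_{H^2}+\big\|(|D|^{\alpha'}-|D|^\alpha)\partial_xu\big\|_{H^2},
\]
where $C$ depends only on $\sup_{t\leq T}\|u(t)\|_{H^3}$. The last term tends to zero uniformly on $[0,T]$.

\end{document}
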